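# The Keller–Miksis equation from the compressible Euler equations: large amplitudes, uniform validity in time, and the sharp lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Keller–Miksis equation, with error bounds, from the free-boundary Euler equations for a spherical bubble in a liquid with sound speed $1/\varepsilon$. The amplitude of the oscillation is arbitrary. For a polytropic bubble excited during a finite time, the error is $O(\varepsilon^2)$ on bounded time intervals and $O(\varepsilon)$ throughout the life of the classical solution. We also find the leading asymptotics of the logarithm of the lifespan, which is of order $\varepsilon^{-2}$ or $\varepsilon^{-3}$ according to the excitation.

## 1. The problem and the results

### 1.1 Previous work

The Keller–Miksis equation [1, 2] is the standard model for large oscillations of a bubble that radiates sound. Its original derivation replaces the Euler equations by a linear wave equation. Prosperetti and Lezzi [3, 4] obtained it, and its second-order corrections, by matched asymptotic expansions without error bounds. Smith and Wang [5] computed the resulting decay of energy by formal multiple scales.

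The best rigorous results for the inviscid fluid problem concern small oscillations.

- Shapiro and Weinstein [6] proved radiative decay for the linearized problem.
- Li and Sini [7] proved that a bubble in a linear transmission model acts as a damped oscillator for times of order $1/\varepsilon$. In [8] they derived the linearized Rayleigh–Plesset equation from the linearized two-phase problem on bounded time intervals.
- Zou [9] treated the nonlinear spherical problem at fixed sound speed. For data at a small distance $d$ from equilibrium, he proved radiative decay and existence up to time $\exp(\mathrm{const}/d)$.

To my knowledge, the nonlinear Keller–Miksis equation has not been justified from the Euler equations, even on a bounded time interval. Sharp lifespan asymptotics are known for small data outside a fixed sphere (Godin [10]). I know of none for a bubble.

We use the main idea of [7]. One first proves a crude bound on a very long time interval. One then reinserts it into a retarded representation of the solution, gaining powers of $\varepsilon$ until the monopole obeys an oscillator equation accurate enough for its whole lifetime. Here the representation is integration along characteristics, and exact algebraic corrections replace the Taylor expansions of [7], so no derivatives are lost. As in [9], the incoming wave acts as the source in an ODE at the wall. We also use Lax's Riccati argument [11], in the manner of John's work on radial waves [12], and classical averaging [13].

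### 1.2 Setting

Fix $n>1$, and put $\kappa=(n-1)/2$ and $\beta=(n+1)/2$. The liquid fills $r>R(t)$ and obeys the Euler equations with the Tait law:

$$\rho_t+r^{-2}(r^2\rho u)_r=0,\qquad u_t+uu_r+p_r/\rho=0,\qquad p=\frac{\rho^n-1}{n\varepsilon^2}.\tag{1}$$

At the wall $r=R(t)$,

$$U:=\dot R=u,\qquad p=P(R,U,t).\tag{2}$$

The given function $P$ is smooth. It and its derivatives are bounded, uniformly in $t\ge0$, for $(R,U)$ in compact subsets of $(0,\infty)\times\mathbb R$. This allows gas pressure, surface tension, the viscous wall stress and a driving pressure. Set

$$c=\frac{\rho^\kappa}{\varepsilon}=\frac1\varepsilon+\kappa\ell,\qquad h=\frac\ell\varepsilon+\frac\kappa2\ell^2 .$$

The first formula defines $\ell$. The quantities $c$ and $h$ are the sound speed and the enthalpy. For bounded $p$,

$$\ell=\varepsilon p+O(\varepsilon^3),\qquad h=p-\tfrac12\varepsilon^2p^2+O(\varepsilon^4),\tag{3}$$

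and these expansions may be differentiated in $p$.

Let $F$ be smooth, bounded with all its derivatives, and zero on a neighbourhood of $(-\infty,0]$. Let $G(s)=\int_0^sF$. We call $F$ a *pulse* if it also vanishes on $[T_0,\infty)$ for some $T_0\ge1$.

Fix any $R_0>0$, $U_0\in\mathbb R$ and $M>0$. The data are $R(0)=R_0$, $u=\phi_r$, and

$$\phi(r,0)=\frac{G(\varepsilon r)}{2\varepsilon r}+\frac{\psi(r)}r,\qquad \ell(r,0)=-\frac{F(\varepsilon r)}{2r}+\frac{\varepsilon\chi(r)}r .\tag{4}$$

The functions $\psi\in C^2$ and $\chi\in C^1$ may depend on $\varepsilon$, subject to

$$\psi(R_0)=-R_0^2U_0,\qquad |\psi'|+|\psi''|\le M\varepsilon r^{-2},\qquad|\chi|+|\chi'|\le Mr^{-2}.$$

The first terms in (4) describe a converging sound wave. In linear acoustics without the bubble, its pressure at the origin would be $-F'(t)$. The other terms describe a source flow and a pressure disturbance of order one.

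We assume $C^1$ compatibility: the pressure condition in (2) and its first time derivative hold at $t=0$. For any $R_0,U_0$, this can be arranged by choosing $\chi(R_0)$ and $\psi''(R_0)$.

We use the classical $C^1$ theory of one-dimensional hyperbolic boundary problems [14]. In Lagrangian coordinates, (1)–(2) is a diagonal system for $(u+\ell,u-\ell,r)$ on a fixed half-line. For small $\varepsilon$, the boundary condition can be solved for $u+\ell$. The theory gives the following.

> There is a $C^1$ solution on a maximal interval $[0,T_\varepsilon)$. For small $\varepsilon$, it is unique and can be continued as long as $(R,U)$ stays in a fixed compact subset of $(0,\infty)\times\mathbb R$, $\rho$ is bounded away from zero, and $u,\ell$ and their first derivatives are bounded.

The Keller–Miksis equation is

$$(1-\varepsilon U)R\dot U+\tfrac32\big(1-\tfrac\varepsilon3U\big)U^2=(1+\varepsilon U)\big(P+F'(t+\varepsilon R)\big)+\varepsilon R\frac{dP}{dt}.\tag{KM}$$

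Let $(\tilde R,\tilde U)$ be its solution with

$$\tilde R(0)=R_0,\qquad \tilde U(0)=U_0+\varepsilon\big(P(R_0,U_0,0)+\tfrac12U_0^2\big).$$

The correction to the velocity accounts for an acoustic initial layer. Let $(\bar R,\bar U)$ be the solution for $\varepsilon=0$, that is, the Rayleigh–Plesset solution.

### 1.3 Results

Throughout, $\varepsilon$ is sufficiently small. The constants $C,\nu>0$ are independent of $\varepsilon$, $r$ and $t$.

Let $\mathcal K\subset(0,\infty)\times\mathbb R$ be a compact rectangle with $(R_0,U_0)$ in its interior. Let $T_{\mathcal K}$ be the supremum of the times $t<T_\varepsilon$ such that $(R,U)\in\mathcal K$ on $[0,t]$. Put $I=[0,T_{\mathcal K})$ if $F$ is a pulse, and $I=[0,\min(T_{\mathcal K},e^{1/\varepsilon}))$ otherwise.

By (1), the form $u\,dr-(h+u^2/2)\,dt$ is closed. So $\phi(\cdot,0)$ extends to a potential with $\phi_r=u$ and $\phi_t=-h-u^2/2$. Put $\Phi(t)=\phi(R(t),t)$.

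**Theorem 1 (general forcing).**

(a) *For $t\in I$,*

$$\begin{gathered}\dot\Phi=\tfrac12U^2-P+\tfrac12\varepsilon^2P^2+O(\varepsilon^4),\\
\Phi+RU-\varepsilon R\big(P+\tfrac12U^2\big)+\varepsilon^2RU\big(P+\tfrac1{10}U^2\big)=F(t+\varepsilon R)+\mathcal R(t),\end{gathered}\tag{5}$$

*where*

$$|\mathcal R|\le C\varepsilon^2\log(2+t)+C\varepsilon(1+t/\varepsilon)^{-2}.\tag{6}$$

*If $F$ is a pulse and $t\ge4T_0$, then*

$$|\mathcal R|\le C(\varepsilon^3+\varepsilon^2t^{-3/2}).\tag{7}$$

(b) *The solution cannot break down by time $e^{1/\varepsilon}$ unless $(R,U)$ first leaves $\mathcal K$.*

(c) *If $\bar R$ exists and is positive on a fixed interval $[0,T]$, then $T_\varepsilon>T$, and on $[0,T]$*

$$|R-\tilde R|\le C\varepsilon^2,\qquad|U-\tilde U|\le C\varepsilon^2+C\varepsilon(1+t/\varepsilon)^{-2}.$$

The next two theorems concern a polytropic bubble.

**Assumption (P).** $F$ is a pulse and $P=P_0(R)-f(t)$, where $f\in C_c^\infty((0,T_0))$ and

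$$P_0(R)=p_gR^{-3\gamma}-2\sigma/R-p_\infty,\qquad p_g,p_\infty>0,\quad\gamma\ge1,\quad\sigma\ge0 .$$

No smallness is imposed on $F$, $f$ or the data.

Since $(RP_0)'<0$, the function $P_0$ has exactly one zero $R_*$, and $P_0'(R_*)<0$. Define

$$V(R)=-\int_{R_*}^Rx^2P_0(x)\,dx,\qquad E(R,U)=\tfrac12R^3U^2+V(R).$$

The sublevel sets of $E$ are compact. Along the Rayleigh–Plesset solution, $|\dot E|=|\bar R^2\bar U(F'-f)|\le C(1+E)$, so this solution is global. For $t\ge T_0$ it is periodic or constant, with some energy $\bar E$.

Let $\mathcal D(E)$ be the time average of $\big(\frac{d^2}{dt^2}\frac{R^3}3\big)^2$ over the unforced Rayleigh–Plesset orbit of energy $E$. Let $\mathcal E$ solve $\mathcal E'=-\mathcal D(\mathcal E)$ with $\mathcal E(0)=\bar E$.

**Theorem 2 (uniform validity).** *Assume (P). Then $(R,U)$ stays in a fixed compact subset of $(0,\infty)\times\mathbb R$, and for all $t<T_\varepsilon$,*

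$$|R-\tilde R|+|U-\tilde U|\le C\varepsilon^2\big(1+te^{-\nu\varepsilon t}\big)+C\varepsilon(1+t/\varepsilon)^{-2}.\tag{8}$$

*In particular, the error is $O(\varepsilon)$ uniformly in time. For $T_0\le t<T_\varepsilon$,*

$$E(R,U)=\mathcal E(\varepsilon t)+O(\varepsilon),\qquad |R-R_*|+|U|\le C(e^{-\nu\varepsilon t}+\varepsilon^2).\tag{9}$$

Estimate (8) needs more than the $O(\varepsilon^2)$ consistency of (KM). A general perturbation of that size changes the energy by order $\varepsilon$ in time $1/\varepsilon$, and hence the phase by order one. We use the fact that the $\varepsilon^2$ terms in (5) are time-reversible.

**Theorem 3 (lifespan).** *Assume (P). Then $T_\varepsilon\ge\exp(\nu/\varepsilon^2)$. In each of the following cases $T_\varepsilon<\infty$, and the first derivatives blow up while $u$ and $\rho$ stay bounded.*

(i) *Suppose that $\liminf_{\varepsilon\to0}A_\varepsilon>0$, where*

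$$A_\varepsilon=\sup_{r\ge R_0}\Big[\tfrac32U_0^2(R_0/r)^4-\chi'(r)+\max\big\{-\psi''(r)/\varepsilon,\ \psi''(r)/\varepsilon+F'(\varepsilon r)\big\}\Big].$$

*Then*

$$\varepsilon^2A_\varepsilon\log T_\varepsilon\to\frac4{n+1}.$$

(ii) *Suppose that the system starts in equilibrium ($R_0=R_*$, $U_0=0$, $F=\psi=\chi=0$) and $f\not\equiv0$. Then $A_*=\max_{t\ge0}\frac{d^3}{dt^3}\frac{\bar R^3}3$ is positive, and*

$$\varepsilon^3\log T_\varepsilon\to\frac2{(n+1)A_*}.$$

For example, a nonzero pulse striking a bubble at rest falls under (i), with $A_\varepsilon=\max F'$.

The results assume spherical symmetry and a prescribed wall-pressure law, as (KM) does. The threshold for $\varepsilon$ depends on the amplitude, so near-sonic collapse is not covered. We do not continue the solution past $T_\varepsilon$.

## 2. Identities and a priori bounds

Equations (1) are equivalent to

$$\ell_t+u\ell_r+c(u_r+2u/r)=0,\qquad u_t+uu_r+c\ell_r=0.\tag{10}$$

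Put $\lambda_\pm=u\pm c$, $L_\pm=\partial_t+\lambda_\pm\partial_r$ and $z_\pm=u\pm\ell$. The integral curves of $L_+$ and $L_-$ are the *outgoing* and *incoming* characteristics. We have

$$L_\pm z_\pm=\mp2cu/r,\qquad L_\pm\phi=\tfrac12u^2-h\pm cu.\tag{11}$$

Define

$$W_\pm=\phi+rz_\pm,\qquad X_\pm=W_\pm\pm\tfrac12\varepsilon rz_\pm^2,\qquad Y=X_-+\tfrac1{10}\varepsilon^2rz_-^3,$$

and $Q_\pm=\frac32z_\pm^2\mp2z_\pm\ell$. From (11) and $c\ell-h=\kappa\ell^2/2$,

$$L_\pm W_\pm=\tfrac32u^2\pm u\ell+\tfrac\kappa2\ell^2=Q_\pm+\tfrac\beta2\ell^2.\tag{12}$$

The large factor $c$ has cancelled. Also by (11),

$$L_\pm(\tfrac12rz_\pm^2)=\tfrac12uz_\pm^2\mp cQ_\pm,\qquad L_-(rz_-^3)=uz_-^3+c(5z_-^3+6\ell z_-^2).$$

Using $\varepsilon c=1+\varepsilon\kappa\ell$, we obtain three more exact identities:

$$L_\pm X_\pm=\Sigma_\pm:=\tfrac\beta2\ell^2\pm\tfrac\varepsilon2uz_\pm^2-\varepsilon\kappa\ell Q_\pm,\tag{13}$$

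$$L_-Y=\tfrac\beta2\ell^2+\varepsilon\ell\big(\tfrac1{10}z_-^2-\kappa Q_-\big)+\tfrac{\varepsilon^2}{10}\big(uz_-^3+\kappa\ell(5z_-^3+6\ell z_-^2)\big),\tag{14}$$

$$L_-(t+\varepsilon r+\varepsilon^2\phi)=-\varepsilon\beta\ell+\varepsilon^2\big(\tfrac12u^2-\kappa u\ell-\tfrac\kappa2\ell^2\big).\tag{15}$$

At $t=0$, (4) gives

$$W_+=\psi'+\varepsilon\chi,\qquad W_-=F(\varepsilon r)+\psi'-\varepsilon\chi .\tag{16}$$

Moreover $\Phi(0)=-R_0U_0$ and $U(0)=U_0+O(\varepsilon)$.

**Lemma 4 (crude bound).** *For $t<T_{\mathcal K}$, we have $|W_\pm|+|\phi|+r(|u|+|\ell|)\le C$.*

*Proof.* We use a continuity argument in time on the bounded region $R(t)\le r\le L-2t/\varepsilon$, with $L$ arbitrary. Assume that $r(|u|+|\ell|)\le2N$ there up to some time.

For $\varepsilon$ small in terms of $N$, we have $\frac12\le\pm\varepsilon\lambda_\pm\le2$. Backward characteristics therefore stay in the region. Incoming ones reach $t=0$, and outgoing ones reach either $t=0$ or the wall. Since $|dt|\le2\varepsilon|dr|$ on them, (12) shows that $W_\pm$ changes by at most $CN^2\varepsilon$ along its characteristic.

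Take $N^2\varepsilon\le1$. By (16), $|W_-|\le C$. At the wall, $W_+=W_-+2R\ell$ and $\Phi=W_--R(U-\ell)$, with $\ell=O(\varepsilon)$. Hence $W_+$ and $\Phi$ are bounded. The identity

$$r\phi=R\Phi+\tfrac12\int_R^r(W_++W_-)\,dr'$$

then bounds $\phi$, and so $rz_\pm=W_\pm-\phi$ is bounded.

These bounds do not depend on $N$ or $L$. Choosing $N$ larger than them and than the initial bound closes the argument. ∎

We record three consequences for a characteristic arc contained in times $[0,t]$.

- On the arc, $\frac12\le\pm\varepsilon\lambda_\pm\le2$ and $\int r^{-2}dt\le C\varepsilon$.
- Its extreme radii satisfy $r_{\max}/r_{\min}\le1+Ct/\varepsilon$.
- Since $L_\pm(t\mp\varepsilon r)=O(\varepsilon/r)$,

$$t\mp\varepsilon r\ \text{ varies along the arc by at most }\ C\varepsilon^2\log(1+Ct/\varepsilon).\tag{17}$$

Given a point $(r,t)$, let $(r_0,0)$ be the starting point of its incoming characteristic. Let $\tau\ge0$ be the starting time of its outgoing characteristic. Then

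$$\varepsilon r_0\ge\varepsilon r+t/2,\qquad0\le t-\tau\le2\varepsilon r.\tag{18}$$

Put $\omega(r)=(1+\varepsilon r)^{-1}$, and note that $1/r\le C\omega$.

**Lemma 5 (improved bound).** *For $t\in I$,*

$$2r\ell=F(\tau)-F(t+\varepsilon r)+O(\varepsilon),\qquad|\ell|\le C\varepsilon\omega .\tag{19}$$

*Proof.* By (12) and (16), $W_-(r,t)=F(\varepsilon r_0)+O(\varepsilon)$. If $t\le e^{1/\varepsilon}$, then (17) gives $\varepsilon r_0=t+\varepsilon r+O(\varepsilon)$. If $t>e^{1/\varepsilon}$, then $F$ is a pulse and $F(\varepsilon r_0)=F(t+\varepsilon r)=0$. In both cases

$$W_-=F(t+\varepsilon r)+O(\varepsilon).$$

If $\tau>0$, the wall relation $W_+=W_-+O(\varepsilon)$ and (12) give $W_+(r,t)=F(\tau)+O(\varepsilon)$. If $\tau=0$, the same follows from (16). Subtracting proves the first claim.

The second claim follows because $|F(\tau)-F(t+\varepsilon r)|\le C\min(1,\varepsilon r)$ by (18). ∎

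## 3. The wall equation: proof of Theorem 1(a)

At the wall, $\dot\Phi=\phi_t+u^2=U^2/2-h$. With (3), this is the first line of (5).

Substituting $z_-=U-\varepsilon P+O(\varepsilon^3)$ in the definition of $Y$ gives

$$Y(R(t),t)=\Phi+RU-\varepsilon R\big(P+\tfrac12U^2\big)+\varepsilon^2RU\big(P+\tfrac1{10}U^2\big)+O(\varepsilon^3).$$

Let $\Gamma$ be the incoming characteristic from $(r_0,0)$ to $(R(t),t)$. By (14) and Lemma 4,

$$|L_-Y|\le C(\ell^2+\varepsilon|\ell|r^{-2}+\varepsilon^2r^{-4})\le C(\ell^2+\varepsilon^2r^{-4}).$$

Therefore

$$|\mathcal R(t)|\le|Y(r_0,0)-F(\varepsilon r_0)|+|F(\varepsilon r_0)-F(t+\varepsilon R)|+C\int_\Gamma\ell^2\,dt+C\varepsilon^3.\tag{20}$$

*Proof of (6).* We have $|F(s)|+|G(s)/s|\le C\min(s,1)$. Thus, at $t=0$,

$$z_-=(W_--\phi)/r=O(r^{-2}+\varepsilon\omega).$$

The first term in (20) is therefore at most $C(\varepsilon r_0^{-2}+\varepsilon^2)$. By (18), $r_0^{-1}\le C(1+t/\varepsilon)^{-1}$.

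For the second term, integrate (15) and use Lemmas 4 and 5:

$$|t+\varepsilon R-\varepsilon r_0|\le C\varepsilon^2+C\varepsilon^3\int_0^{r_0}\omega\,dr\le C\varepsilon^2\log(2+t).$$

The third term is at most $C\varepsilon^3\int_0^\infty\omega^2dr=C\varepsilon^2$. This proves (6).

*Proof of (7).* Now $\varepsilon r_0\ge t/2>T_0$, so the second term in (20) vanishes. Since $G$ is bounded, $z_-(r_0,0)=O(\varepsilon^{-1}r_0^{-2})$. The first term is therefore $O(\varepsilon^3+\varepsilon^2t^{-3})$.

Let $(r',t')\in\Gamma$, and let $\tau'$ be the starting time of its outgoing characteristic. We have $t'+\varepsilon r'\ge t/2$, so $F(t'+\varepsilon r')=0$. Where $F(\tau')=0$ as well, (19) gives $\ell=O(\varepsilon/r')$. These points contribute $O(\varepsilon^3)$ to $\int_\Gamma\ell^2dt$.

At the remaining points, $0<\tau'<T_0$. By (18),

$$t/2\le t'+\varepsilon r'\le T_0+3\varepsilon r'.$$

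Hence $\varepsilon r'\ge t/12$, and $\ell^2\le C\varepsilon^2t^{-2}$ by Lemma 4.

By (17), these points also satisfy $|t'-\varepsilon r'|\le C\log(2+t)$. Along $\Gamma$, the quantity $t'-\varepsilon r'$ increases at rate at least one. The points therefore occupy a set of times of measure at most $C\log(2+t)$. Their contribution is at most $C\varepsilon^2t^{-2}\log(2+t)\le C\varepsilon^2t^{-3/2}$. ∎

## 4. Derivative estimates

Put $a_\pm=\partial_tX_\pm$. Then

$$\partial_tz_\pm=\frac{a_\pm-\phi_t}{r(1\pm\varepsilon z_\pm)},\qquad \phi_t=-h-\tfrac12u^2=O(\omega).\tag{21}$$

By (11) and (21), all first derivatives of $u$ and $\ell$ are $O(1+|a_+|+|a_-|)$. The same holds for $\dot U=u_t+uu_r$ at the wall.

The next lemma decouples the two families. Its constants do not depend on any bound for $a_\pm$.

**Lemma 6.** *Let $\delta=C_1\varepsilon^2\log(1/\varepsilon)$, with $C_1$ sufficiently large. Along a characteristic of $L_\pm$ with times in $I$, parametrized by $r$, there is a $C^1$ function $Z$ such that*

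$$|a_\pm-Z|\le\delta(1+|Z|),\qquad\frac{dZ}{dr}=b\,(Z+\eta)^2,\tag{22}$$

*where $|\eta(r)|\le\delta$ and $b(r)=\dfrac{\beta\varepsilon^2}{2r}(1+O(\varepsilon))$.*

*Proof.* The substitution $(\varepsilon,\ell,c)\mapsto(-\varepsilon,-\ell,-c)$ interchanges the two families in all the identities, and leaves the sizes of all terms unchanged. So we treat the plus sign and drop the index.

Regard $u=z-\ell$, $c$, $\lambda=\varepsilon^{-1}+z+(\kappa-1)\ell$ and $\Sigma$ as functions of $(z,\ell)$. Put

$$s=1/\lambda,\qquad g=s\Sigma,\qquad \mu=\frac{c^2-u^2}{2c},\qquad D=\partial_r+s\partial_t .$$

Then $DX=g$, and along the characteristic

$$Da=(g_z-s_za)z_t+(g_\ell-s_\ell a)\ell_t.\tag{23}$$

This is valid for $C^1$ solutions. Indeed, let $j>0$ be the derivative of the flow of $dt/dr=s$ with respect to its initial time. Then $Dj=(\partial_ts)j$. Differentiating the integrated form of $DX=g$ gives $D(aj)=(\partial_tg)j$, and (23) follows.

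From (10) we have

$$\ell_t-u_t=(c-u)(\ell_r-u_r)-2cu/r,\qquad L_+\ell=c(\ell_r-u_r-2u/r).$$

Eliminating $\ell_r-u_r$ gives

$$\ell_t=\tfrac12z_t-u^2/r+\mu D\ell.\tag{24}$$

To remove the term $D\ell$, set $y=ma+k$, where

$$m(z,\ell)=\exp\int_0^\ell\mu s_\ell\,d\ell',\qquad k(z,\ell)=-\int_0^\ell m\mu g_\ell\,d\ell'.$$

Use (23), (24) and the identity $-(s_z+s_\ell/2)=\beta s^2/2$. The terms in $D\ell$ cancel, leaving

$$Dy=m\big(\tfrac\beta2s^2a+g_z+\tfrac12g_\ell\big)z_t-m(g_\ell-s_\ell a)\frac{u^2}r+(m_za+k_z)Dz.\tag{25}$$

By Lemmas 4 and 5, $z=O(\omega)$, $\ell=O(\varepsilon\omega)$ and $Dz=-2cus/r=O(\omega/r)$. On this range of $(z,\ell)$:

- $s=\varepsilon(1+O(\varepsilon))$, with first derivatives $O(\varepsilon^2)$ and second derivatives $O(\varepsilon^3)$;
- $\mu=O(1/\varepsilon)$ and $\mu_z=O(1)$;
- $g_z,g_\ell,g_{z\ell}=O(\varepsilon^2\omega)$, because $\Sigma-\beta\ell^2/2$ is $\varepsilon$ times a cubic form in $(z,\ell)$.

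It follows that $m-1=O(\varepsilon^2\omega)$, $m_z=O(\varepsilon^3\omega)$ and $k,k_z=O(\varepsilon^2\omega^2)$.

Insert (21) and $a=(y-k)/m$ in (25). This gives

$$Dy=\frac{\beta\varepsilon^2}{2r}(1+O(\varepsilon))\,y^2+b_1y+b_0,\qquad|b_0|+|b_1|\le C\varepsilon^2\omega/r .$$

Hence $\int(|b_0|+|b_1|)\,|dr|\le C\varepsilon^2\log(1/\varepsilon)$, however long the characteristic is. Integrating from its starting point, put

$$J=e^{-\int b_1},\qquad\eta=\int Jb_0,\qquad Z=Jy-\eta.$$

These functions satisfy (22). ∎

**Transport.** Suppose that $a_\pm$ starts on an arc with a value $a^0=O(1)$, and that

$$d:=(|a^0|+\delta)\,\varepsilon^2\log(r_{\max}/r_{\min})$$

is small. The function $N=|Z|+\delta$ satisfies $|N'|\le bN^2$, so it stays below twice its starting value. Integrating (22) then gives

$$|a_\pm-a^0|\le Cd\,|a^0|+C\delta\quad\text{on the arc}.\tag{26}$$

**Reflection.** At the wall $\Sigma_\pm=O(\varepsilon)$, so

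$$\frac d{dt}X_\pm(R(t),t)=a_\pm+U\frac{\Sigma_\pm-a_\pm}{\lambda_\pm}=(1+O(\varepsilon))a_\pm+O(\varepsilon^2).\tag{27}$$

There we also have $X_+-X_-=2R\ell+\varepsilon R(U^2+\ell^2)$. Differentiating this and using (3) gives

$$a_+-a_-=2\varepsilon\frac d{dt}\Big[R\big(P+\tfrac12U^2\big)\Big]+O\big(\varepsilon|a_+|+\varepsilon|a_-|+\varepsilon^2\big).\tag{28}$$

Since $\dot U=O(1+|a_+|+|a_-|)$, it follows that

$$a_+=a_-+O\big(\varepsilon(1+|a_-|)\big)\quad\text{at the wall}.\tag{29}$$

**Initial values.** We have

$$a_\pm=\partial_tW_\pm\pm\varepsilon z_\pm(\partial_tW_\pm-\phi_t),\qquad \partial_tW_\pm=L_\pm W_\pm-\lambda_\pm\partial_rW_\pm.$$

At $t=0$, $u=U_0R_0^2/r^2+O(\varepsilon)$ and $\ell=O(\varepsilon)$. So (12) and (16) give

$$\begin{aligned}a_+(r,0)&=\tfrac32U_0^2(R_0/r)^4-\chi'-\psi''/\varepsilon+O(\varepsilon),\\
a_-(r,0)&=\tfrac32U_0^2(R_0/r)^4-\chi'+\psi''/\varepsilon+F'(\varepsilon r)+O(\varepsilon).\end{aligned}\tag{30}$$

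The same formulas show that $|a_\pm(r,0)|\le C\omega(r)$ when $F$ is a pulse.

**Proof of Theorem 1(b).** For $t\le e^{1/\varepsilon}$, we have $d=O(\varepsilon)$ on every arc with bounded starting value. By (26) and (30), $a_-$ is bounded. By (29) and (30), the starting values of $a_+$ are bounded, and then (26) bounds $a_+$ everywhere. The continuation criterion applies. ∎

**Proof of Theorem 1(c).** Choose $\mathcal K$ to contain the Rayleigh–Plesset trajectory on $[0,T]$ in its interior. Smooth dependence on $\varepsilon$ gives $(\tilde R,\tilde U)=(\bar R,\bar U)+O(\varepsilon)$ on $[0,T]$.

Write $\tilde P=P(\tilde R,\tilde U,t)$, and define $\tilde\Phi$ by the first equation below. Differentiation shows that (KM) is equivalent to the second:

$$\tilde\Phi+\tilde R\tilde U-\varepsilon\tilde R\big(\tilde P+\tfrac12\tilde U^2\big)=F(t+\varepsilon\tilde R),\qquad\frac{d\tilde\Phi}{dt}=\tfrac12\tilde U^2-\tilde P.\tag{31}$$

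Our choice of $\tilde U(0)$ gives $\tilde\Phi(0)=\Phi(0)+O(\varepsilon^2)$. Subtracting (31) from (5), for $t\in[0,T]\cap I$, yields

$$|U-\tilde U|\le C\big(|R-\tilde R|+|\Phi-\tilde\Phi|+\varepsilon^2+|\mathcal R|\big).$$

By (6), the integral of $|\mathcal R|$ over these times is $O(\varepsilon^2)$. Gronwall's inequality gives

$$|R-\tilde R|+|\Phi-\tilde\Phi|\le C\varepsilon^2.\tag{32}$$

Thus $(R,U)$ stays away from $\partial\mathcal K$. By (b), $T_\varepsilon>T$, and the estimates hold on all of $[0,T]$. ∎

## 5. Proof of Theorem 2

Choose $\mathcal K$ to contain in its interior both the Rayleigh–Plesset trajectory and the set $\{E\le\bar E+1\}$. Theorem 1 covers $t\le T_1:=4T_0$. We consider each solution for $t\ge T_1$, as long as it remains in $\mathcal K$. Put

$$e(t)=\varepsilon^3+\varepsilon^2t^{-3/2}.$$

For fixed $\nu>0$,

$$\int_{T_1}^t\exp(-\nu\varepsilon(t-t'))\,e(t')\,dt'\le C\varepsilon^2.\tag{33}$$

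Symbols introduced below are local to this section.

**Step 1: a planar system.** Let $x=(R,\Phi)$, $v=-\Phi/R$ and $B=P_0(R)+v^2/2$. Let $\vartheta=1$ for the Euler solution and $\vartheta=0$ for the Keller–Miksis solution. Solving (5) or (31) for $U$, and using (7), gives

$$U=v+\varepsilon B+\varepsilon^2H^\vartheta+O(e),\qquad H^\vartheta=vB-\vartheta v\big(P_0+\tfrac1{10}v^2\big).\tag{34}$$

Hence $\dot x=\mathbf f_0+\varepsilon\mathbf f_1+\varepsilon^2\mathbf f_2^\vartheta+O(e)$, where

$$\mathbf f_0=\big(v,\tfrac12v^2-P_0\big),\qquad\mathbf f_1=(B,vB),\qquad\mathbf f_2^\vartheta=\big(H^\vartheta,\ \tfrac12B^2+vH^\vartheta+\tfrac\vartheta2P_0^2\big).$$

All three fields vanish at $(R_*,0)$. The fields $\mathbf f_0$ and $\mathbf f_2^\vartheta$ are *reversible*: their first components are odd in $\Phi$ and their second components are even.

For $E=E(R,v)=R\Phi^2/2+V(R)$, direct calculation gives

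$$dE\cdot\mathbf f_0=0,\qquad dE\cdot\mathbf f_1=-R^2B^2.\tag{35}$$

**Step 2: coordinates that are smooth at the equilibrium.** The function $\zeta_1(R)=\operatorname{sgn}(R-R_*)\sqrt{2V(R)}$ is a smooth diffeomorphism from $(0,\infty)$ onto $\mathbb R$. Put $\zeta=\zeta_1-iR^{3/2}v$. Then $E=|\zeta|^2/2$, and $\mathbf f_0$ becomes

$$\dot\zeta=iq\zeta,\qquad q=R^{-3/2}\zeta_1'(R)>0 .$$

The reflection $\Phi\mapsto-\Phi$ becomes complex conjugation.

For a function $w$ put $w_\theta(\zeta)=w(e^{i\theta}\zeta)$. For a vector field $w$ put $w_\theta(\zeta)=e^{-i\theta}w(e^{i\theta}\zeta)$. In both cases define

$$\langle w\rangle=\frac1{2\pi}\int_0^{2\pi}w_\theta\,d\theta,\qquad \mathcal Iw=\frac1{2\pi}\int_0^{2\pi}\theta\,w_\theta\,d\theta,\qquad\mathcal Lw=\partial_\theta w_\theta|_{\theta=0}.$$

These operations preserve smoothness, also at the origin. If $\langle w\rangle=0$, then $\mathcal Iw$ is the unique solution $w'$ of $\mathcal Lw'=w$ with zero mean.

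Let $\Omega=\langle1/q\rangle^{-1}$, $\Theta=\mathcal I(\Omega/q-1)$ and $\xi=e^{i\Theta}\zeta$. The map $\zeta\mapsto\xi$ preserves each circle about the origin, has degree one on it, and has Jacobian $1+\mathcal L\Theta=\Omega/q>0$. It is therefore a diffeomorphism of the plane.

Since $q$ is even under conjugation, $\Theta$ is odd, so this map commutes with conjugation. In the coordinate $\xi$ we have $\mathbf f_0=i\Omega\xi$, and reversibility reads $\mathbf f(\bar\xi)=-\overline{\mathbf f(\xi)}$. From now on, all averages are taken in $\xi$.

**Step 3: averaging twice.** Write $[\mathbf f,w]=Dw\,\mathbf f-D\mathbf f\,w$. Then

$$[\mathbf f_0,w]=\Omega\mathcal Lw-(d\Omega\cdot w)\,i\xi.$$

If $\langle\mathbf f\rangle=0$, the equation $[\mathbf f_0,w]=\mathbf f$ therefore has the smooth solution

$$w=w'+\Omega^{-1}\mathcal I(d\Omega\cdot w')\,i\xi,\qquad w'=\Omega^{-1}\mathcal I\mathbf f .$$

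Here we used $\langle d\Omega\cdot w'\rangle=0$. If $\mathbf f(0)=0$, then $w(0)=0$.

The substitution $\xi\mapsto\xi+\varepsilon^jw(\xi)$ subtracts $[\mathbf f_0,w]$ from the coefficient of $\varepsilon^j$ in the equation. Apply it first with $j=1$ to replace $\mathbf f_1$ by its mean. This substitution is the same for both values of $\vartheta$. It adds to $\mathbf f_2^\vartheta$ a field $\mathbf g$ that is independent of $\vartheta$ and vanishes at $0$.

A second substitution, with $j=2$, gives a variable $y$ satisfying

$$\dot y=\mathbf f_0+\varepsilon\langle\mathbf f_1\rangle+\varepsilon^2\langle\mathbf g\rangle+\varepsilon^2\langle\mathbf f_2^\vartheta\rangle+O(e).$$

Both substitutions fix the origin and are diffeomorphisms on any fixed disc for small $\varepsilon$.

A smooth rotation-invariant field has the form $m(|y|)y$, with $m$ complex-valued and smooth on $[0,\infty)$. If the field is also reversible, evaluation on the real axis shows that $m$ is purely imaginary. Averaging preserves reversibility, so this applies to $\langle\mathbf f_2^\vartheta\rangle$. Thus

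$$\dot y=\big(i\Omega_\varepsilon^\vartheta(|y|)-\varepsilon D_\varepsilon(|y|)\big)y+O(e).\tag{36}$$

The real functions $\Omega_\varepsilon^\vartheta$ and $D_\varepsilon$ are bounded in $C^1$ on bounded intervals, and

$$\Omega^1_\varepsilon-\Omega^0_\varepsilon=O(\varepsilon^2),\qquad D_\varepsilon=D_0+O(\varepsilon).$$

The damping $D_\varepsilon$ is the same for both solutions.

**Step 4: decay.** By (35), $s^2D_0(s)$ is the mean of $R^2B^2$ on the circle $|\xi|=s$. The flow of $\mathbf f_0$ traverses this circle at constant speed, and along it $RB=\frac{d^2}{dt^2}(R^3/3)$. Hence

$$s^2D_0(s)=\mathcal D(s^2/2).\tag{37}$$

This is positive for $s>0$, because $R$ is periodic and not constant. Near the equilibrium, $R^2B^2=|P_0'(R_*)|\zeta_1^2+O(s^3)$, so $D_0(0)=|P_0'(R_*)|/2>0$. Thus $D_\varepsilon\ge\nu$ on the range in question.

Write $y$ for the Euler solution and $\tilde y$ for the Keller–Miksis solution. Both $s=|y|$ and $\tilde s=|\tilde y|$ satisfy, almost everywhere,

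$$\dot s=-\varepsilon sD_\varepsilon(s)+O(e).\tag{38}$$

By (33),

$$s(t)\le s(T_1)\exp(-\nu\varepsilon(t-T_1))+C\varepsilon^2,\tag{39}$$

and likewise for $\tilde s$. Hence $E(R,U)\le\bar E+O(\varepsilon)$ for both solutions, so neither leaves $\mathcal K$. In particular $T_{\mathcal K}=T_\varepsilon$, and $\tilde R$ is global. The second estimate in (9) follows from (34) and (39).

**Step 5: comparison.** By (32), $|y-\tilde y|\le C\varepsilon^2$ at $t=T_1$. Subtracting the two equations (38) gives

$$\frac d{dt}(s-\tilde s)=-\varepsilon k(t)(s-\tilde s)+O(e),$$

where $k$ is a difference quotient of $sD_\varepsilon(s)$.

We have $|k|\le C$. By (39), $k\ge D_0(0)/2$ once $t\ge C/\varepsilon$. After decreasing $\nu$, the propagator of this linear equation from $t'$ to $t$ is therefore at most $C\exp(-\nu\varepsilon(t-t'))$. By (33),

$$|s-\tilde s|\le C\varepsilon^2.$$

The coefficients multiplying $y$ and $\tilde y$ in (36) thus differ by $O(\varepsilon^2)$. Consequently, almost everywhere,

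$$\frac d{dt}|y-\tilde y|\le-\nu\varepsilon|y-\tilde y|+C\varepsilon^2\tilde s+Ce .$$

With (33) and (39), this gives $|y-\tilde y|\le C\varepsilon^2(1+t\exp(-\nu\varepsilon t))$. The changes of variables for the two solutions differ by $O(\varepsilon^2)$. Undoing them and using (34) proves (8).

Finally, by (37), the function $\bar s(t)=\sqrt{2\mathcal E(\varepsilon t)}$ satisfies (38) with error $O(\varepsilon^2)$. It is $O(\exp(-\nu\varepsilon t))$, and $\bar s(T_1)=s(T_1)+O(\varepsilon)$. The same propagator bound gives $|s-\bar s|\le C\varepsilon$. This is the first estimate in (9). ∎

## 6. Proof of Theorem 3

By Theorem 2, $I=[0,T_\varepsilon)$. By Lemma 4, breakdown can occur only through blow-up of first derivatives.

We work with times $t\le T^\sharp:=\exp(\varepsilon^{-7/2})$. This exceeds all the lifespans claimed in (i) and (ii).

**The incoming family.** On an incoming characteristic, $|a_-(r_0,0)|\le C\omega(r_0)$. So the quantity $d$ in (26) satisfies

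$$d\le C\varepsilon^2\log(1/\varepsilon)+C\delta\varepsilon^{-3/2}=o(1).$$

Therefore, uniformly,

$$a_-(r,t)=(1+o(1))\,a_-(r_0,0)+O(\delta).\tag{40}$$

In particular, $a_-$ is bounded. By (29) and (30), so are the starting values of $a_+$ on all outgoing characteristics.

**The outgoing family.** Let $\alpha=\alpha(\varepsilon)$ satisfy $\nu\varepsilon\le\alpha\le C$, so that $\delta=o(\alpha)$. Put $\Lambda=2/(\beta\varepsilon^2\alpha)$. Consider two conditions.

- **(L)** Every starting value of $a_+$ is at most $(1+o(1))\alpha$.
- **(U)** Some outgoing characteristic starts at a point $(r_1,t_1)$ with $r_1\le C/\varepsilon$, $t_1\le C$ and $a_+\ge(1-o(1))\alpha$.

*Condition (L) implies $\log T_\varepsilon\ge(1-o(1))\Lambda$.* On an outgoing characteristic, $Z$ is nondecreasing by (22), so it is bounded below. The function $N=\max(Z,0)+\delta$ satisfies $N'\le bN^2$. Hence, with $r_1$ the starting radius,

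$$\frac1N\ge\frac{1-o(1)}\alpha-\frac{\beta\varepsilon^2}2(1+O(\varepsilon))\log\frac r{r_1}.$$

Fix $\theta\in(0,1)$. For $t\le\exp((1-\theta)\Lambda)$,

$$\log(r/r_1)\le\log(1+Ct/\varepsilon)\le(1-\theta+o(1))\Lambda.$$

So $N\le2\alpha/\theta$ for small $\varepsilon$. Thus $a_+$ stays bounded, and the solution continues up to this time.

*Condition (U) implies $\log T_\varepsilon\le(1+o(1))\Lambda$.* On the characteristic in (U), the function $N=Z-\delta$ starts at a value at least $(1-o(1))\alpha$ and satisfies $N'\ge bN^2$. It cannot stay finite beyond $\log(r/r_1)=(1+o(1))\Lambda$. The characteristic persists as long as the solution does, and on it $t\le t_1+2\varepsilon r$. This gives the bound.

Condition (L) always holds when $\alpha$ is a large constant. This proves $T_\varepsilon\ge\exp(\nu/\varepsilon^2)$. It remains to verify (L) and (U) with the same $\alpha$ in each case.

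**Case (i).** Take $\alpha=A_\varepsilon$. By (30),

$$\sup_r\max_\pm a_\pm(r,0)=A_\varepsilon+O(\varepsilon).$$

Together with (40) and (29), this gives (L).

The expression defining $A_\varepsilon$ is $O(r^{-2})$ for $\varepsilon r\ge T_0$. Hence one of $a_\pm(r,0)$ is at least $A_\varepsilon-C\varepsilon$ at some $r\le T_0/\varepsilon$. If it is $a_+$, then (U) holds. If it is $a_-$, its incoming characteristic reaches the wall by time $2T_0$, and (U) follows from (40) and (29).

Thus $\varepsilon^2A_\varepsilon\log T_\varepsilon\to2/\beta=4/(n+1)$.

**Case (ii).** Here $a_\pm=0$ initially. By (40), $a_-=O(\delta)$. At the wall, (29) gives $a_+=O(\varepsilon)$, and so $\dot U=O(1)$.

By (27), $\frac d{dt}X_-(R(t),t)=O(\delta)$. Differentiating the wall value $X_-=\Phi+R(U-\ell)-\frac\varepsilon2R(U-\ell)^2$ therefore gives

$$R\dot U+\tfrac32U^2=P+O(\varepsilon).$$

Substituting this in (28), we find at the wall

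$$a_+=2\varepsilon\Psi(R,U,t)+O(\delta),\qquad\Psi=U\big(2P+RP_0'(R)-U^2\big)-Rf'(t).\tag{41}$$

Along the Rayleigh–Plesset solution, $\Psi=\frac{d^3}{dt^3}(\bar R^3/3)$. This function is periodic for $t\ge T_0$, so it attains its maximum $A_*$ at a finite time $t_*$.

Suppose that $A_*\le0$. The first two derivatives of $\bar R^3$ vanish at $t=0$, so $\bar R^3$ would be concave, nonincreasing and positive on $[0,\infty)$. It would then be constant, which forces $f\equiv0$. Hence $A_*>0$.

Take $\alpha=2\varepsilon A_*$. By Theorem 1(c) and (41), condition (U) holds with $t_1=t_*$, and the bound in (L) holds for starting times $t\le T_0$.

For $t\ge T_0$, the function $\Psi$ does not depend on $t$, and

$$\partial_U\Psi=(2-3\gamma)p_gR^{-3\gamma}-2\sigma/R-2p_\infty-3U^2<0 .$$

Its maximum over $\{E\le\bar E\}$ is therefore attained on $\{E=\bar E\}$. This set is the final Rayleigh–Plesset orbit, so the maximum is at most $A_*$. By (9), $E(R,U)\le\bar E+C\varepsilon$. Hence $\Psi(R,U,t)\le A_*+o(1)$ uniformly for $t\ge T_0$, which completes the proof of (L).

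Therefore

$$\varepsilon^3\log T_\varepsilon\to\frac1{\beta A_*}=\frac2{(n+1)A_*}.\qquad∎$$
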